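\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newcommand{\Qp}{\mathbf{Q}_p}
\newcommand{\Zp}{\mathbf{Z}_p}
\newcommand{\Cp}{\mathbf{C}_p}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\WW}{\mathcal{W}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\on}{\operatorname}
\newcommand{\RG}{\mathrm{R}\Gamma}
\newcommand{\Iw}{\mathrm{Iw}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\dcris}{\mathbf{D}_{\mathrm{cris}}}
\newcommand{\ddR}{\mathbf{D}_{\mathrm{dR}}}
\newcommand{\ddif}{\mathbf{D}_{\mathrm{dif}}}
\newcommand{\Tam}{\on{Tam}}
\newcommand{\Fil}{\on{Fil}}
\newcommand{\Ind}{\on{Ind}}
\newcommand{\sgn}{\on{sgn}}
\newcommand{\ur}{\on{ur}}
\renewcommand{\phi}{\varphi}
\renewcommand{\thesection}{\Roman{section}}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemm}[prop]{Lemma}
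\newtheorem{coro}[prop]{Corollary}
\theoremstyle{remark}
\newtheorem{rema}[prop]{Remark}

\title[Beyond $\delta_{\Zp}(V)$ and $C_{EP}(V)$]{The conjecture $\delta_{\Zp}(V)$ for all $p$-adic representations, and a square root of $C_{EP}(V)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a Perrin-Riou regulator for every $p$-adic representation $V$, de Rham or not, and show that its determinant is a unit of the Iwasawa algebra times an explicit Gamma factor of the Sen weights. This extends $\delta_{\Zp}(V)$ to all $V$ and leads to $C_{EP}(V)$ for all de Rham $V$. When $V$ is self-dual, $C_{EP}(V)$ carries no information. In the symplectic case we prove a finer formula, which gives Tamagawa numbers modulo squares in terms of root numbers.
\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section*{Introduction}

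Let $p$ be an odd prime, and let $L$ be a finite extension of $\Qp$ with integers $\OO$, uniformizer $\varpi$, residue field $k$ and normalized valuation $v_L$. Berger \cite{Be02} proved the conjectures $C_{EP}(V)$ of Fontaine and Perrin-Riou and $\delta_{\Zp}(V)$ of Perrin-Riou, over an unramified base, for certain representations whose constituents are crystalline with a filtration of length at most $p-1$. We strengthen these theorems in two ways:
\begin{enumerate}
\item we remove every hypothesis from $\delta_{\Zp}(V)$, so that $V$ need not even be Hodge--Tate;
\item we prove $C_{EP}(V)$ for de Rham $V$, and extract its square root when $V$ is symplectic and self-dual.
\end{enumerate}
We work with $L$-representations of $G=G_{\Qp}$. Induction preserves both conjectures and Tamagawa numbers, so this covers every finite extension of $\Qp$ as base field. All lattices in representations are Galois stable.

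Here is what $C_{EP}(V)$ says. A lattice $T\subset V$ has a fundamental line $\Delta(T)=\det\RG(\Qp,T)\otimes\ell(T)$, where $\ell(T)$ is $\det T$ multiplied by an unramified period. Suppose that $V$ is de Rham, with Hodge--Tate weights $r_1,\dots,r_d$ and Weil--Deligne representation $W(V)$. Put
\[ w(V)=\varepsilon(W(V))\prod_i\Gamma^*(r_i)^{-1}, \]
where $\Gamma^*(r)=(r-1)!$ for $r\geq1$ and $\Gamma^*(r)=(-1)^r/(-r)!$ for $r\leq0$. The Bloch--Kato exponential, its dual and the de Rham comparison isomorphism trivialize $\Delta(V)$ after extension of scalars. Multiplying by $w(V)$ gives a basis $\omega^{\dR}(V)$ of $\Delta(V)$, and $C_{EP}(V)$ asserts that it generates $\Delta(T)$ (see \cite{BB,FK}). Equivalently, $|w(V)|$ computes the quotient $\Tam(T)/\Tam(T^*(1))$. For crystalline $V$, the conjecture $\delta_{\Zp}(V)$ is the analogous statement over $\Lambda=\OO[[\Gamma]]$, where $\Gamma=\{\sigma_a\}\simeq\Zp^\times$: it computes the determinant of Perrin-Riou's regulator up to $\Lambda^\times$.

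Now let $V$ be arbitrary, with Sen weights $w_1,\dots,w_d$. Let $D$ be its $(\phi,\Gamma)$-module over the Robba ring in the variable $\pi$, let $Y=1+\pi$, and let $\nabla$ be the infinitesimal action of $\Gamma$. For a character $\kappa$ of $\Gamma$, put $s=\kappa'(1)$ and $z_n=\kappa(\exp p^n)$. Let $S_m$ be the polynomial with $S_m(j)=\sum_{0\leq i<j}i^m$ for $j\geq0$, and put
\[ G_s(X)=\exp\Bigl(-\sum_{m\geq1}\frac{S_m(X)}{m s^m}\Bigr). \]
This is Stirling's series for $s^{-X}\Gamma(s+1)/\Gamma(s+1-X)$. It converges $p$-adically when $|s|$ is large. For $y\in D^{\psi=1}$, define an element of the fibre $D|_{z_n}$ at $Y=z_n$ by
\begin{equation}\label{reg}
\LL_{\kappa,n}(y)=\sum_{a\in(\ZZ/p^n)^\times}\kappa(a)^{-1}\bigl(G_s(\nabla)\,\psi^n(Y^{-1}\sigma_ay)\bigr)(z_n).
\end{equation}
This makes sense for $\kappa$ in certain affinoids $U_{I,n}$, which are annuli near the boundary of weight space with finitely many small discs removed (\S\ref{constr}).

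\begin{main}\label{A}
Let $T$ be a lattice in any $p$-adic representation $V$. Let $\beta$ be a basis of ${\det}_\Lambda^{-1}\RG_{\Iw}(\Qp,T)$, and let $e$ be a basis of $\ell(T)\subset\det D$, with $\phi(e)=\alpha e$. There is a unit $u\in\Lambda^\times$ with the following property. For every admissible pair $(I,n)$ and every $\kappa\in U_{I,n}$, formula \eqref{reg} induces an isomorphism $H^1(\Qp,V(\kappa^{-1}))\to D|_{z_n}$, and
\[ (\det\LL_{\kappa,n})(\beta)=u(\kappa)\,\alpha^{-n}\prod_{i=1}^dG_s(w_i)\cdot e. \]
\end{main}

For crystalline $V$ this is $\delta_{\Zp}(V)$ (Remark \ref{cris}). In general, evaluating at $\kappa=1$ yields a canonical generator of $\Delta(T)$. We show that it equals $\omega^{\dR}(V)$ whenever the latter is defined. This gives the part of Kato's local $\varepsilon$-conjecture that we need for our second goal.

\begin{main}\label{B}
If $V$ is de Rham, then $\omega^{\dR}(V)$ generates $\Delta(T)$, and its image in $\Delta(T/\varpi)$ depends only on $T/\varpi$.
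\end{main}

A \emph{polarization} of $V$ is a nondegenerate alternating equivariant pairing $V\times V\to L(1)$. If $T$ is self-dual for a polarization, then $w(V)=\pm1$ and $C_{EP}(V)$ reads $1=1$. We show that the sign $w(V)$ then controls the Tamagawa numbers themselves, modulo squares. For a finite $\OO[G]$-module $N$, let $\sgn(N)$ be the value at $-1\in\Qp^\times$ of the character ${\det}_kN^{\mathrm{ss}}$. Put $\sgn[T_1:T_2]=\sgn((T_1+T_2)/(T_1\cap T_2))$.

\begin{main}\label{C}
Let $V$ be de Rham. For $i=1,2$, let $T_i$ be a lattice which is self-dual for a polarization $\langle\,,\rangle_i$ of $V$. Write $\langle x,y\rangle_2=\langle bx,y\rangle_1$, and let $V_\lambda$ be the generalized eigenspaces of $b$ over $\overline L$. Compute Tamagawa numbers with respect to one basis of $\det t(V)$, where $t(V)=\ddR(V)/\Fil^0$. Then
\[ (-1)^{v_L(\Tam(T_1)/\Tam(T_2))}=\sgn[T_1:T_2]\cdot(-1)^{v_L(\Pi)},\qquad \Pi=\prod_{w(V_\lambda)=-1}\lambda\ \in L^\times. \]
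\end{main}

Theorem \ref{C} applies to isogenies with Lagrangian kernel. It also applies to lattices $T\otimes\ZZ[X_i]$, where $X_1,X_2$ are Galois sets with isomorphic rational permutation representations, and so relates the Tamagawa numbers of $T$ over different fields. As an application of its proof, the finiteness of Tate--Shafarevich groups implies the parity conjecture for all abelian varieties over number fields (Corollary \ref{parity}).

Benois and Berger \cite{BB} proved both conjectures for crystalline representations over an unramified base, and this was extended to abelian twists in \cite{LVZ}. Tate motives over any base are treated in \cite{FKM}. Nakamura \cite{Na17a} constructed $\varepsilon$-isomorphisms for trianguline $(\phi,\Gamma)$-modules, and rank two is the subject of \cite{Na17b,RJ}. Cases of Theorem \ref{C} were known for abelian varieties under conditions on the reduction \cite{CFKS,DD09}, and for isogenies of elliptic curves \cite{Ce}. The idea of reading an $\varepsilon$-isomorphism as an orientation of $H^1$ is due, in rank two, to Burungale, Kobayashi, Nakamura and Ota \cite{BKNO}.

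The proofs go as follows. The determinant of \eqref{reg} is multiplicative in exact sequences and is known in rank one. It therefore continues analytically to all of weight space for crystalline $V$, and then for all $V$ by density. The quotient of $\omega^{\dR}(V)$ by this continuation depends only on $W(V)$, and tends to $1$ under very ramified twists. Kato's reciprocity law for Lubin--Tate groups shows that these twists do not change it. Finally, Theorem \ref{B} determines the orientation of the Lagrangian $H^1_f$, and Theorem \ref{C} follows by comparing lattices in a quadratic space of cochains.

\section{$(\phi,\Gamma)$-modules}

\subsection{Reminders and notation}\label{rem}

Coefficient fields lie in $\overline{\mathbf Q}_p$. We fix compatible roots of unity $\zeta_{p^n}$. Local constants are taken for the additive character $\Psi(p^{-n})=\zeta_{p^n}$ and the measure with $\on{vol}(\Zp)=1$. Uniformizers correspond to geometric Frobenius elements, and $\ur(\alpha)$ is the unramified character sending $p$ to $\alpha$. The cyclotomic character $\chi$ has weight $1$. We put $t=\log Y$, $\Gamma_n=1+p^n\Zp$ and $\gamma_n=\sigma_{\exp p^n}$. The space $\WW$ of characters of $\Gamma$ is a union of $p-1$ open discs.

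Let $A$ be a reduced affinoid algebra and $D$ a $(\phi,\Gamma)$-module of rank $d$ over the Robba ring $\RR_A$. It is defined on some annulus $\rho_0\leq|\pi|<1$, and we take $\rho_0$ close enough to $1$ that $|t|_{\rho_0}\geq1$. We write $D^I$ for its sections over $|\pi|\in I$. Note that $D^{\psi=1}\subset D^{[\rho_0,1)}$. We use the following results of \cite{KPX}.
\begin{itemize}
\item The complex $\RG(D)$ is perfect, commutes with base change, has Euler characteristic $-d$ and satisfies Tate duality.
\item The cohomology of the family $D(\kappa^{-1})$ over $\on{Sp}A\times\WW$ is computed by $\psi-1:D\to D$, in degrees $1$ and $2$. If $A=L$, then $H^0(D(\kappa^{-1}))$ and $H^2(D(\kappa^{-1}))$ vanish for all but finitely many $\kappa$.
\item We have $\det D=\RR_A\otimes_A\ell(D)$, where $\ell(D)$ is an invertible $A$-module on which $\phi$ and $\Gamma$ act through a character $\delta_D:\Qp^\times\to A^\times$.
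\end{itemize}
If $H^0$ or $H^2$ is nonzero at $\kappa$, then $s$ is congruent modulo $\ZZ$ to a Sen weight of $D$. Indeed, the nonzero submodules of a module of rank one are its multiples by powers of $t$.

Put $\Delta(D)=\det\RG(D)\otimes\ell(D)$, and let $\Delta_{\Iw}(D)$ be the line bundle $\Delta(D(\kappa^{-1}))$ on $\on{Sp}A\times\WW$. Where $H^0$ and $H^2$ vanish fibrewise, $\Delta(D)=\on{Hom}(\det H^1(D),\ell(D))$. Determinants are graded, so this identification respects exact sequences. Duality trivializes $\Delta(D)\otimes\Delta(D^*(1))$.

For a representation $T$ over a complete noetherian local $\OO$-algebra $R$ with finite residue field, one puts $\ell(T)=\det T\otimes(W(\overline{\mathbf F}_p)\hat\otimes R)^{\phi=\det T(p)}$. The resulting line $\Delta(T)$ commutes with base change and gives back $\Delta(D)$ on the generic fibre \cite{Na17a}.

We need the main theorem of \cite{Na17a}, with its construction in \S4.1 there.

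\begin{prop}[Nakamura]\label{rk1}
For $D$ of rank one, $\Delta(D)$ has a basis which is compatible with base change and duality, and which equals $\omega^{\dR}(D)$ when $D$ is de Rham. If $D=\RR_Le$ with $e\in\ell(D)$, then for all but finitely many $\kappa$ the basis of $\Delta(D(\kappa^{-1}))$ is given by
\[ y\mapsto f(\kappa)e,\qquad\text{where }y\in(\RR_L^+e)^{\psi=1},\quad(1-\phi)y=f\cdot(Y^{-1}e),\quad f\in\OO(\WW). \]
\end{prop}

The sign of Fontaine's isomorphism between $D^{\psi=1}$ and Iwasawa cohomology is a matter of convention. We fix it so that this formula holds.

\subsection{A density principle}

Let $R^\square$ be the framed deformation ring of a representation of $G$ over $k$. B\"ockle, Iyengar and Pa\v sk\=unas proved that $R^\square$ is an $\OO$-flat normal domain \cite{BIP1}; here we use $p\neq2$. They also proved that crystalline points are Zariski dense in its rigid generic fibre \cite{BIP2}.

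\begin{lemm}\label{dens}
Let $\mathcal P$ be a property of $(\phi,\Gamma)$-modules over finite extensions of $L$, insensitive to extension of scalars. Suppose that:
\begin{enumerate}
\item $\mathcal P$ holds in rank one;
\item if $0\to D'\to D\to\RR(\delta)\to0$ is exact, then $\mathcal P(D')\Leftrightarrow\mathcal P(D)$;
\item $\mathcal P$ is Zariski closed in families over reduced affinoids.
\end{enumerate}
Then $\mathcal P$ holds for every $D$.
\end{lemm}

\begin{proof}
By (1) and (2), $\mathcal P$ holds for trianguline modules, hence for crystalline representations. By (3), \cite{BC} and density, it holds for \'etale modules.

For the rest we use the slope filtration \cite{Ke} and a device of Liu \cite{Liu}. The property $\mathcal P(\,\cdot\otimes\ur(\alpha))$ satisfies the same hypotheses, so we may assume that the slopes of $D$ are $\geq0$. We induct on $\deg D=v_L(\delta_D(p))$. If it is $0$, then $D$ is \'etale.

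Otherwise let $D_0\subset D$ be the part of slope $0$, and let $Q=D/D_0\neq0$. Choose $\delta$ with $v_L(\delta(p))=-1$ and $H^2(D_0(\delta^{-1}))=0$. Since $H^1(Q(\delta^{-1}))\neq0$, there is an extension $0\to D\to E\to\RR(\delta)\to0$ such that $E/D_0$ is a nonsplit extension of $\RR(\delta)$ by $Q$. Nonzero submodules of $Q$ have degree $\geq1$, and proper submodules of $\RR(\delta)$ have degree $\geq0$. A submodule of $E/D_0$ of negative degree would therefore split the extension. So $E$ has slopes $\geq0$ and degree $\deg D-1$. By induction $\mathcal P(E)$ holds, and (2) gives $\mathcal P(D)$.
\end{proof}

\section{The conjecture $\delta_{\Zp}(V)$}

\subsection{Construction of the regulator}\label{constr}

Let $I=[\rho_1,\rho_2]$, with endpoints in $p^{\mathbf Q}$ and $\rho_0^{1/p}\leq\rho_1\leq\rho_2^p<1$. Put
\[ U_{I,n}=\{\kappa\in\WW:\ |z_n-1|\in I,\ |\log z_n|\geq|p|\}. \]
In each component of $\WW$ this is a closed annulus with finitely many smaller open discs removed. It is therefore connected there, and it contains the Shilov boundary of the annulus. Since $\log z_n=p^ns$, we have $|s|\geq p^{n-1}$ on $U_{I,n}$.

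Choose $M\geq1$ bounding the operator norms of $\nabla$ and $t$ on $D^I$, and the Sen weights. As $(m+1)!\,S_m\in\ZZ[X]$, the $m$-th term of $\log G_s(X)$ has norm at most $(p^3M^2/|s|)^m$ on the disc $|X|\leq M$. So for $n$ large, $G_s(X)$ is analytic on $U_{I,n}\times\{|X|\leq M\}$, and it tends to $1$ uniformly as $n\to\infty$. From $S_m(X+1)-S_m(X)=X^m$ we get
\begin{equation}\label{fe}
G_s(X+1)=(1-X/s)\,G_s(X),\qquad G_s(0)=1.
\end{equation}
Put $G_D(s)=\prod_iG_s(w_i)$, a unit on $\on{Sp}A\times U_{I,n}$.

Let $a=1+p^nb\in\Gamma_n$ act on $D^I$ by $a*x=Y^b\sigma_ax$. Then $\psi^n(Y^{-1}\sigma_ay)=a*\psi^n(Y^{-1}y)$.

\begin{lemm}\label{equiv}
For $n$ large, the map $E(x)=(G_s(\nabla)x)(z_n)$ satisfies $E(a*x)=\kappa(a)E(x)$ on $U_{I,n}$, for all $a\in\Gamma_n$ and $x\in D^I$.
\end{lemm}

\begin{proof}
The infinitesimal generator of the action $*$ is $\nabla+p^{-n}t$. Since $\nabla t=t(\nabla+1)$ and $t(z_n)=p^ns$, formula \eqref{fe} gives
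\[ E(p^{-n}tx)=s\,(G_s(\nabla+1)x)(z_n)=E((s-\nabla)x). \]
Hence the function $b\mapsto\kappa(a)^{-1}E(a*x)$ has derivative zero on $\Zp$. As $Y^{-b}\nabla Y^b=\nabla+bt$, this function equals
\[ z_n^{\,b-p^{-n}\log a}\,\bigl(G_s(\nabla+bt)\exp(\log(a)\nabla)x\bigr)(z_n). \]
The exponent of $z_n$ lies in $p^n\Zp\langle b\rangle$. So for $n$ large in terms of $D$ and $I$, the function is a single power series converging on $|b|\leq1$. It is therefore constant.
\end{proof}

We call $(I,n)$ \emph{admissible} if $n$ is large enough for all of the above and $p^{n-1}>M$. For such a pair, \eqref{reg} is independent of the representatives $a$. It defines a continuous map on $D^{[\rho_0,1)}$ which satisfies $\LL_{\kappa,n}\circ\sigma_a=\kappa(a)\LL_{\kappa,n}$ and kills the image of $\phi$. On $\on{Sp}A\times U_{I,n}$, the groups $H^0$ and $H^2$ vanish fibrewise because $|s|>M$. We thus obtain a map of vector bundles of rank $d$,
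\[ \LL_{\kappa,n}:H^1(D(\kappa^{-1}))\to D|_{z_n}, \]
which is functorial in $D$ and commutes with base change. Define a section of $\Delta_{\Iw}(D)$ over $\on{Sp}A\times U_{I,n}$ by
\begin{equation}\label{omega}
\omega_{I,n}(D)=\kappa(-1)^d\,\delta_D(-p^n)\,G_D(s)^{-1}\det\LL_{\kappa,n}.
\end{equation}
It is multiplicative in short exact sequences.

\subsection{Continuation of the determinant}

\begin{prop}\label{cont}
There is a unique basis $\omega_{\Iw}(D)$ of $\Delta_{\Iw}(D)$ over $\on{Sp}A\times\WW$ which restricts to $\omega_{I,n}(D)$ for every admissible pair. Let $\omega(D)$ be its value at $\kappa=1$. Then $\omega$ is compatible with base change and exact sequences, and in rank one it is Nakamura's basis. The value of $\omega_{\Iw}(D)$ at $\kappa$ is $\omega(D(\kappa^{-1}))$, and $(\omega(D)\otimes\omega(D^*(1)))^2=1$.
\end{prop}

\begin{proof}
Enlarging $I$ does not change \eqref{omega}. The affinoid $U_{I,n}\cap U_{I,n+1}$ meets every component of $\WW$. On it we have $\LL_{\kappa,n}=\phi\circ\LL_{\kappa,n+1}$, where $\phi:D|_{z_{n+1}}\to D|_{z_n}$. Indeed, both sides are equivariant and kill the image of $\phi$, so it suffices to compare them on elements $Y\phi^{n+1}(x)$. There the equality says that $\phi$ commutes with $\nabla$. Hence $\omega_{I,n}=\omega_{I,n+1}$ on the overlap. By connectedness, a global section which extends one $\omega_{I,n}$ extends them all, and it is unique.

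For $D$ over a field, let $\mathcal P(D)$ be the existence of such a section. We check the hypotheses of Lemma \ref{dens}.

In rank one, $\LL_{\kappa,n}(Ye)=\delta_D(p)^{-n}G_D(s)e$ and $Y^{-1}e=\delta_D(-1)\sigma_{-1}(Ye)$. With the notation of Proposition \ref{rk1}, this gives $\omega_{I,n}(y)=f(\kappa)e$. So $\omega_{I,n}$ extends to Nakamura's basis. This proves (1). It also proves (2), by multiplicativity, since that basis vanishes nowhere.

For (3), take a family $D$ and fix $I$. Let $\WW_n=\{|z_n-1|\leq\rho_2\}$. A fibre $D_x$ satisfies $\mathcal P$ if and only if $\omega_{I,n}(D_x)$ extends to $\WW_n$ for all $n$ admissible for $D$. By the maximum principle, $\OO(\WW_n)$ is a closed subspace of the Banach space $\OO(U_{I,n})$, so it has a closed complement $B$. Write $\Delta_{\Iw}(D)$, over $\on{Sp}A\times\WW_n$, as a summand of a free module. The obstruction to extending $\omega_{I,n}(D)$ is then a tuple of elements of $A\hat\otimes B$. Their coordinates in a Banach basis of $B$ are elements of $A$, and the section extends at $x$ exactly when these all vanish at $x$. This proves (3).

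So $\mathcal P$ always holds. Since $A$ is reduced, the coordinates just considered are zero, and $\omega_{\Iw}(D)$ exists in families. Compatibility with base change and exact sequences follows from uniqueness. The last two assertions are closed conditions, hold in rank one, and are equalities between multiplicative quantities. They follow from Lemma \ref{dens} again. Together they show that $\omega_{\Iw}(D)$ vanishes nowhere.
\end{proof}

\subsection{Integrality}

\begin{prop}\label{int}
Let $T$ be a lattice in any representation $V$. Then $\omega_{\Iw}(V)$ is a $\Lambda$-basis of ${\det}_\Lambda\RG_{\Iw}(\Qp,T)\otimes\ell(T)$. In particular $\omega(V)$ generates $\Delta(T)$. Its image in $\Delta(T/\varpi)$ depends only on $T/\varpi$.
\end{prop}

\begin{proof}
Choose a basis of the integral overconvergent module $D^\dagger(T)$ with exterior product $e$. Use it to define Gauss norms $|\cdot|_\rho$ for $\rho\in[\rho_0,1)$, increasing $\rho_0$ if necessary. A Laurent series $f$ with integral coefficients which converges on $[\rho_0,1)$ satisfies $|f|_\rho\leq\rho^{-c}$, by convexity. Here $c$ depends only on a bound for $|f|_{\rho_0}$.

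The basis $1,\pi,\dots,\pi^{p-1}$ of $\RR$ over $\phi(\RR)$ is orthogonal for $|\cdot|_\rho$, and $\psi(\pi^i)=(-1)^i$ for $0\leq i<p$. So $|\psi f|_{\rho^p}\leq\rho^{1-p}|f|_\rho$. The inverse of the matrix of $\phi$ is integral. Hence there is $c_0$ such that $|\psi x|_{\rho^p}\leq\rho^{-c_0}|x|_\rho$ for $x\in D^{[\rho_0,1)}$ and $\rho^p\geq\rho_0$. For $c\geq c_0$, the set
\[ \{x:\ |x|_\rho\leq\rho^{-c}\text{ for all }\rho\in[\rho_0,1)\} \]
is therefore stable under $\psi$. Given $y\in H^1_{\Iw}(\Qp,T)=D^\dagger(T)^{\psi=1}$ (see \cite{CC}), this set contains all the $Y^{-1}\sigma_ay$ once $c$ is large. Since $G_s(\nabla)\to1$, we get $|\LL_{\kappa,n}(y)|\leq\rho_1^{-c}$ on $U_{I,n}$ for $n$ large, with $c$ independent of $I$.

Work on one component of $\Lambda$. The module $H^2_{\Iw}$ and the torsion of $H^1_{\Iw}$ are finitely generated over $\OO$. So $\beta=q\cdot y_1\wedge\dots\wedge y_d$, with $y_i\in H^1_{\Iw}(\Qp,T)$ and $q$ a unit of $\Lambda_{(\varpi)}$. Then $|q(\kappa)|\to1$ at the boundary of $\WW$. Write $\omega_{\Iw}(V)(\beta)=fe$, with $f$ analytic on the disc. The maximum principle and the estimate above give $|f|\leq\rho_1^{-cd}$ everywhere. Letting $\rho_1\to1$, we find $f\in\Lambda$. The same holds for $T^*(1)$, so duality gives $|f|=1$ everywhere. Thus $f\in\Lambda^\times$.

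Finally, divide $\omega$ by a basis of $\Delta$ of the universal deformation over $R^\square$. We get an analytic function of absolute value $1$ on the generic fibre. Since $R^\square$ is normal, this function is a unit of $R^\square$ by \cite[7.3.6]{dJ}. Its reduction is therefore the same at every point.
\end{proof}

Theorem \ref{A} follows from \eqref{omega} and Propositions \ref{cont} and \ref{int}, since $\kappa(-1)^d\delta_D(-1)$ is a unit of $\Lambda$.

\begin{rema}\label{cris}
Let $V$ be crystalline, with weights $r_i\geq0$ of sum $h$. If $(1-\phi)y=\sum_jf_j\cdot Y\otimes m_j$ with $m_j\in\dcris(V)$, then Perrin-Riou's regulator sends $y$ to $\sum f_jm_j$ (see \cite{Be03}). Since $\nabla m_j=0$, we have $\LL_{\kappa,n}(y)=\sum f_j(\kappa)\phi^{-n}(m_j)$. So Theorem \ref{A} says that the determinant of her regulator, in the bases $\beta$ and $t^{-h}e$, is $u\prod_is(s-1)\cdots(s-r_i+1)$. This is $\delta_{\Zp}(V)$.
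\end{rema}

\section{The Bloch--Kato exponential}

\subsection{Reminders on de Rham modules}\label{dr}

Let $D$ be de Rham over $L$, with weights of sum $h$. The complex $\RG_f(D)=[\dcris(D)\to\dcris(D)\oplus t(D)]$ has determinant $\det^{-1}t(D)$. The triangle
\begin{equation}\label{tri}
\RG_f(D)\to\RG(D)\to\RG_f(D^*(1))^*[-2]
\end{equation}
and the equality $t(D^*(1))^*=\Fil^0\ddR(D)$ give an isomorphism $\theta:\det^{-1}\RG(D)\to\det\ddR(D)$. Let $\iota_m$ be localization at $Y=\zeta_{p^m}$, and embed $\ell(D)$ in $\det\ddif(D)$ by $e\mapsto\iota_m(\phi^me)$. Then
\[ \omega^{\dR}(D)=w(D)\,t^h\,\theta. \]
This is the de Rham $\varepsilon$-isomorphism of \cite{FK} and \cite[\S3.3]{Na17a}, and the latter shows that it is multiplicative in exact sequences. Ordering conventions contribute signs which depend only on the weights, and we shall not need to know them.

Define $c(D)\in L^\times$ by $\omega^{\dR}(D)=c(D)\,\omega(D)$. Then $c$ is multiplicative and equals $1$ in rank one. We shall prove that $c=1$.

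Call $D$ \emph{totally ramified} if $W(D)$ has no inertia invariants. In that case $H^0(D)=H^2(D)=0$, and $\theta$ comes from the exact sequence
\[ 0\to t(D)\xrightarrow{\exp}H^1(D)\xrightarrow{\exp^*}\Fil^0\ddR(D)\to0. \]
Let $\gamma$ be a generator of $\Gamma$. We have the following formulas \cite[\S2]{Na14}.
\begin{itemize}
\item If $\tilde x\in D[1/t]$ and $\iota_m(\tilde x)\equiv x\bmod\ddif^+(D)$ for $m\gg0$, then $\exp(x)=[(\gamma-1)\tilde x,(\phi-1)\tilde x]$.
\item The element $\exp^*[y,y']$ is the class of $\iota_m(y)/\log\chi(\gamma)$ in $\ddif^+(D)/(\gamma-1)=\Fil^0\ddR(D)$.
\end{itemize}

\subsection{Changing the filtration}

The next lemma is close to the main result of Ishida and Nakamura \cite{IN}.

\begin{lemm}\label{fil}
There is a homomorphism $c$ from the Grothendieck group of $\overline{\mathbf Q}_p$-representations of the Weil group to $\overline{\mathbf Q}_p^\times$, such that $c(D)=c(W(D))$. For each $W$ there is $j(W)\in\ZZ$ with $c(W\otimes\ur(\alpha))=c(W)\,\alpha^{j(W)}$.
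\end{lemm}

\begin{proof}
De Rham modules correspond to Weil--Deligne representations with a filtration \cite{Be08}. An irreducible representation of dimension $>1$ is totally ramified. For the first assertion it therefore suffices to show that $c(D)$ is independent of the filtration when $D$ is totally ramified.

Let $r$ be the smallest weight of $D$, and replace $\Fil^{-r}$ by a hyperplane in it. This gives a submodule $i:D'\subset D$ in which one weight $r$ has become $r+1$, and $\ell(D')=t\,\ell(D)$. Any two filtrations lead by such steps to a common one, with all weights equal. So we must show that $c(D')=c(D)$.

By \eqref{fe}, \eqref{omega} and the functoriality of $\LL$, we have
\begin{equation}\label{mod}
t\,\omega_{\Iw}(D)\circ\det H^1(i)=(r-s)\,\omega_{\Iw}(D')
\end{equation}
on $U_{I,n}$. By continuation, this holds near $\kappa=1$. If $r\neq0$, then $\Fil^0$ is unchanged and $H^1(i)$ is an isomorphism compatible with $\theta$. So \eqref{mod} shows that $c(D')/c(D)$ depends only on the weights.

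Suppose that $r=0$, and let $x\in\Fil^0\ddR(D)\setminus\Fil^0\ddR(D')$. The kernel of $H^1(i)$ is spanned by $\xi_1=\exp_{D'}(x)=[(\gamma-1)\tilde x,(\phi-1)\tilde x]$, and here $\tilde x\in D$. Take $\kappa=1+s\log\chi$ over $L[s]/s^2$. Lift $\xi_1$ to $H^1(D'(\kappa^{-1}))$ by adding $s(y,y')$, with $y,y'\in D'$. Subtracting the coboundary of $\tilde x$, we see that the lift maps to $s\xi$ in $H^1(D(\kappa^{-1}))$, where
\[ \xi=[y+\log\chi(\gamma)\,\gamma\tilde x,\ y']. \]
Thus $\exp^*\xi\equiv x\bmod\Fil^0\ddR(D')$. Complete $\xi_1$ to a basis $\xi_1,\dots,\xi_d$ of $H^1(D')$. Then $\theta(\xi\wedge i\xi_2\wedge\dots\wedge i\xi_d)=\pm\theta(\xi_1\wedge\dots\wedge\xi_d)$, while the coefficient of $s$ in \eqref{mod} gives
\[ t\,\omega(D)(\xi\wedge i\xi_2\wedge\dots\wedge i\xi_d)=-\omega(D')(\xi_1\wedge\dots\wedge\xi_d). \]
Again $c(D')/c(D)$ depends only on the weights. In both cases, taking $D$ and $D'$ to be sums of modules of rank one shows that the quotient is $1$.

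For the second assertion, take $D$ totally ramified with all weights $0$. The formula for $\exp^*$ shows that $\theta$ is analytic in the family $D\otimes\ur(\alpha)$, and the local constant is a monomial in $\alpha$. So $c(D\otimes\ur(\alpha))$ is an invertible analytic function on $\mathbf G_m$, hence a monomial.
\end{proof}

\subsection{Very ramified twists}

\begin{lemm}\label{lim}
For every $W$, we have $c(W\otimes\eta^{-1})\to1$ as the conductor of the finite order character $\eta$ of $\Gamma$ tends to infinity.
\end{lemm}

\begin{proof}
Let $D$ have all weights $0$ and $W(D)=W$, and put $\delta=\delta_D=\det W$. Choose $m_0$ large, so that for $m\geq m_0$ the group $\Gamma_m$ acts trivially on the fibres of $D$ at the primitive $p^m$-th roots of unity. Choose $I$ containing $|\zeta_{p^{m_0}}-1|$. Let $\eta$ have conductor $p^m$, where $m=n+m_0$ and $n$ is large. Then $\eta(\gamma_n)=\zeta_{p^{m_0}}^{a_0}$ for a unit $a_0$. Let $\LL^0$ be given by \eqref{reg} at $\kappa=\eta$, with $G_s(\nabla)$ omitted.

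We first compute $\omega^{\dR}$. By the reciprocity law of \cite{CC,Na14}, the dual exponential of the class of $y\in D^{\psi=1}$ in $H^1(D(\eta^{-1}))$ is a universal constant times $p^{-m}F(y)$, where
\[ F(y)=\sum_{a\in(\ZZ/p^m)^\times}\eta(a)^{-1}(\sigma_ay)(\zeta_{p^m}). \]
The map $F$ is $\eta$-equivariant, and it kills the image of $\phi$ because $\eta$ is primitive. Put $\mathfrak g(\eta)=\sum_a\eta(a)^{-1}\zeta_{p^m}^a$. Replacing $a$ by $a\exp(p^n)$ shows that the part of this sum over a class modulo $p^{m_0}$ vanishes, except for the class of $a_0$. Hence
\[ F(Y\phi^nx)=\mathfrak g(\eta)\,\phi^n\bigl((\sigma_{a_0}x)(\zeta_{p^{m_0}})\bigr). \]
It follows that $F=\mathfrak g(\eta)\,\phi^n\sigma_{a_0}\LL^0$, and $\det F=\mathfrak g(\eta)^d\delta(p^na_0)\det\LL^0$.

By Deligne's formula for very ramified twists \cite[4.16]{De},
\[ \varepsilon(W\otimes\eta^{-1})=\mathfrak g(\eta^{-1})^d\,\delta(-p^m/a_0). \]
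Also $\mathfrak g(\eta)\mathfrak g(\eta^{-1})=\eta(-1)p^m$, and the embedding of $\ell(D)$ contributes $\delta(p)^{-m}$. We obtain
\begin{equation}\label{high}
\omega^{\dR}(D(\eta^{-1}))=C_d\,\eta(-1)^d\,\delta(-p^n)\det\LL^0,
\end{equation}
where $C_d$ depends only on $d$.

The character $\eta$ lies in one of the discs removed from $U_{I,n}$, so we need to interpolate across these discs. Let $Z$ be the annulus $|z-1|\in I$, and let $N=D^I\hat\otimes_L\OO(Z)$. Restriction to $Y=z$ is a surjection $\on{ev}:N\to D^I$ with kernel $(Y-z)N$. Choose an $\OO(Z)$-linear section $\varsigma$.

The operators $P_n:x\mapsto\gamma_n*x-zx$ tend to $Y-z$ in norm. So $(P_n,\varsigma):N\oplus D^I\to N$ is bijective for $n$ large. Let $E_n:N\to D^I$ be the map with $E_nP_n=0$ and $E_n\varsigma=1$. After any base change on $Z$, a continuous linear map $E$ with $EP_n=0$ equals $(E\varsigma)E_n$. This has two consequences.
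\begin{itemize}
\item At a primitive $p^{m_0}$-th root of unity we have $\on{ev}\circ P_n=0$, so $E_n=\on{ev}$ there.
\item On $|\log z|\geq|p|$, Lemma \ref{equiv} gives $\on{ev}\circ G_s(\nabla)=u_nE_n$, where $u_n=\on{ev}\circ G_s(\nabla)\circ\varsigma$ tends uniformly to $1$.
\end{itemize}
Use $E_n$ in place of $\on{ev}\circ G_s(\nabla)$ in \eqref{reg} and \eqref{omega}, noting that $G_D=1$. For $n$ large this defines a section $\omega'_n$ of $\Delta_{\Iw}(D)$ on the whole of $\{|z_n-1|\in I\}$. The analytic function $\omega'_n/\omega_{\Iw}(D)$ equals $\det u_n^{-1}$ on $U_{I,n}$. By the maximum principle it tends to $1$ uniformly on the whole region.

Evaluating at $\eta$ and using \eqref{high}, we get $c(W\otimes\eta^{-1})\to C_d$. Taking $W$ trivial shows that $C_d=1$.
\end{proof}

\subsection{Induced characters}

Let $K/\Qp$ have degree $d$, uniformizer $\pi_K$ and residue field of order $q=p^f$, and let $L$ contain its conjugates. Take a Lubin--Tate group for $\pi_K$, with invariant derivation $\partial$, a generator $(\xi_n)$ of its Tate module, and tower $(K_n)$. Identify $\on{Gal}(K_\infty/K)$ with $\OO_K^\times$, and let $x$ be the tautological character. We use two results.

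\emph{Kato's reciprocity law} (\cite[II.2.1.7]{Ka}; see also \cite{SV}). Let $u$ be a norm compatible system of units, with Coleman series $f_u$, and let $r,n\geq1$. The class of $u$ in $H^1(K_n,x^{-r}(1))$ has dual exponential $\pi_K^{-nr}(\partial^r\log f_u)(\xi_n)$ times a basis of $\Fil^0\ddR(x^{-r}(1))$. This basis is independent of $u$ and $n$.

\emph{Fourier theory} \cite{ST}. The locally $K$-analytic characters of $\OO_K^\times$ form a smooth quasi-Stein rigid group $\mathfrak X$ of dimension one, with finitely many geometric components. Locally $K$-analytic distributions define analytic functions on $\mathfrak X_{\Cp}$. There are $\Omega\in\Cp^\times$ and an additive character $\Psi_K$ of conductor $\OO_K$ with the following property. Every power series $F$ converging on the open unit disc comes from such a distribution $\mu$ on $\OO_K$, and
\[ (\partial^iF)([b]\xi_n)=\Omega^i\int a^i\,\Psi_K(ab/\pi_K^n)\,\mu(a). \]

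For $\kappa\in\mathfrak X$ put $V_\kappa=\Ind_K^{\Qp}(\kappa^{-1}(1))$. Call $\kappa$ \emph{classical} if $\kappa=\nu x^r$, with $r\geq1$ and $\nu\neq1$ of finite order. Then $V_\kappa$ is totally ramified, with weights $1-r,1,\dots,1$.

\begin{lemm}\label{mero}
Let $\mathfrak Y$ be a geometric component of $\mathfrak X$ containing a classical point. There are a nonzero meromorphic function $H$ on $\mathfrak Y_{\Cp}$, constants $A_r\in\Cp^\times$ and a unit $b_0\in\OO_K^\times$ such that
\[ c(V_{\nu x^r})=A_r\,\nu(b_0)\,H(\nu x^r) \]
at the classical points of $\mathfrak Y$, with finitely many exceptions in each affinoid.
\end{lemm}

\begin{proof}
Enlarge $L$, and let $\on{Sp}A\subset\mathfrak Y$ be a geometrically connected affinoid open containing a classical point. It contains infinitely many, since $x^{(q-1)p^i}\to1$. Let $V_A$ be the family $(V_\kappa)$, and let $v\in V_A$ be the basis of the inducing character.

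The kernel of the Sen operator of $V_A(-1)$ has generic rank $d-1$, because $\kappa$ is $K$-analytic. By Sen theory in families \cite{BC} and Galois descent, there are generically independent elements
\[ b_2,\dots,b_d\in(\Cp\hat\otimes V_A(-1))^G. \]
Tensor the sequence $0\to\Qp(1)\to(\mathbf B^+_{\mathrm{cris}})^{\phi=p}\to\Cp\to0$ with $V_A(-1)$. The connecting map sends the $b_i$ to classes $y_i\in H^1(\Qp,V_A)$. At a classical point, $(\Cp\otimes V_\kappa(-1))^G=t(V_\kappa)$ and the connecting map is $\exp$.

A system of units $u$ gives a further class $y_u\in H^1(\Qp,V_A)$. These classes span $H^1(\Qp,V_\kappa)$ when $\kappa\neq1$. This follows by descent, since $\OO_K^\times$ acts trivially on $H^2_{\Iw}(K_\infty,\Zp(1))$ and on the quotient of $H^1_{\Iw}(K_\infty,\Zp(1))$ by the units. So we can choose $u$ such that $y=y_u\wedge y_2\wedge\dots\wedge y_d$ is generically nonzero.

We compute $\omega^{\dR}(V_\kappa)(y)$ at a classical point $\kappa=\nu x^r$ where the $b_i$ are independent. Let $n$ be the conductor of $\nu$, and write $\sim$ for equality up to a nonzero factor depending only on $r$. We reduce modulo $t$ and project along $\Cp\otimes_{\Qp}L\to\Cp$; this is injective on $\ell(V_\kappa)$. By Kato's law and Shapiro's lemma, $t^{1-r}\exp^*(y_u)$ becomes
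\[ \sim\ \pi_K^{-nr}\sum_{b\in(\OO_K/\pi_K^n)^\times}\nu(b)^{-1}(\partial^r\log f_u)([b]\xi_n)\cdot v. \]
The other cosets of $G_K$ contribute nothing. Indeed, the weight $1-r$ occurs only at the identity embedding of $K$, so they are killed by the projection.

Let $\mu$ be the distribution of $\partial\log f_u$. Put
\[ J(\kappa)=\int_{\OO_K^\times}\kappa(a)a^{-1}\mu(a),\qquad\mathfrak g_K(\nu)=\sum_b\nu(b)^{-1}\Psi_K(b/\pi_K^n). \]
The sum over $b$ above equals $\Omega^{r-1}\mathfrak g_K(\nu)J(\kappa)$.

The Weil character of $\kappa^{-1}(1)$ is $\nu^{-1}$ on $\OO_K^\times$, and it sends $\pi_K$ to $\pi_K^r/q$. Local constants are inductive in degree zero, so Tate's formula gives
\[ \varepsilon(W(V_\kappa))\sim\nu(-b_0)\,(\pi_K^r/q)^n\,\mathfrak g_K(\nu^{-1}). \]
Here $b_0$ is a fixed unit, which accounts for the change from $\Psi\circ\on{Tr}$ to $\Psi_K$. Since $\mathfrak g_K(\nu)\mathfrak g_K(\nu^{-1})=\nu(-1)q^n$, the conductor disappears:
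\[ \omega^{\dR}(V_\kappa)(y)=A_r\,\nu(b_0)\,J(\kappa)\;v\wedge b_2\wedge\dots\wedge b_d. \]
We take $H=J\cdot(v\wedge b_2\wedge\dots\wedge b_d)/\omega(V_A)(y)$. This is a quotient of two meromorphic sections of $\Cp\hat\otimes_L\det V_A$. The constants $A_r$ and $b_0$ do not depend on $A$. The functions obtained on nested affinoids thus agree at infinitely many points, and they glue.
\end{proof}

\begin{prop}\label{comp}
For every de Rham $D$, we have $\omega^{\dR}(D)=\omega(D)$.
\end{prop}

\begin{proof}
For $\nu\neq1$ of finite order, put $c_\nu=c(\Ind\nu^{-1})$ and $j_\nu=j(\Ind\nu^{-1})$. If $\alpha^f=\pi_K$, Lemma \ref{fil} gives $c(V_{\nu x^r})=c_\nu(\alpha^r/p)^{j_\nu}$. Let $\mathfrak Y$ be the component of $\nu$. Let $\nu'\neq\nu^{-1}$ have finite order and lie in the neutral component. For almost all $r$ divisible by a suitable integer, Lemma \ref{mero} gives
\[ \frac{H(\nu'\nu x^r)}{H(\nu x^r)}=\nu'(b_0)^{-1}\,\frac{c_{\nu\nu'}}{c_\nu}\,(\alpha^r/p)^{j_{\nu\nu'}-j_\nu}. \]
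Outside a finite set, the left side is nonzero and $p$-adically continuous in $r$. Since $|\alpha|<1$, this forces $j_{\nu\nu'}=j_\nu$. The meromorphic function $H(\nu'\kappa)/H(\kappa)$ then takes one value infinitely often in an affinoid, so it is constant. Hence $j_\nu$ and $c_{\nu\nu'}/c_\nu$ are independent of $\nu\in\mathfrak Y$.

Let $\eta$ run through the characters of $\Gamma$ of $p$-power order. They form a divisible group, so $\eta_K=\eta\circ N_{K/\Qp}$ lies in the neutral component of $\mathfrak X$. Moreover $(\Ind\nu^{-1})\otimes\eta^{-1}$ is an unramified twist of $\Ind(\nu\eta_K)^{-1}$. Apply Lemma \ref{lim} to $\Ind\nu^{-1}$ and to its twist by $\ur(p)$. We get $j_\nu=0$, and then $c_{\nu\eta_K}\to1$. For fixed $\eta$ it follows that
\[ c_{\nu\eta_K}/c_\nu=\lim_{\eta'}c_{\nu\eta'_K\eta_K}/c_{\nu\eta'_K}=1, \]
and therefore $c_\nu=1$. So $c$ is trivial on every representation induced from a ramified character.

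Let $K_0$ be the maximal unramified subfield of $K$. Local Galois groups are solvable, so $\Ind_K^{K_0}1-1$ is a sum of monomial representations, by the theorem of Uchida and van der Waall \cite{Uc}. It has no inertia invariants, so the inducing characters are ramified. As $\Ind_{K_0}^{\Qp}1$ is a sum of characters, $c$ is also trivial on the unramified twists of $\Ind_K^{\Qp}1$. By Brauer's theorem, $c=1$.
\end{proof}

Propositions \ref{int} and \ref{comp} prove Theorem \ref{B}.

\section{Computation of Tamagawa numbers}

\subsection{Lagrangians}

Let $P_\bullet$ be a minimal projective resolution of $\Zp$ by profinite $\Zp[[G]]$-modules, and put $C^i(N)=\on{Hom}_G(P_i,N)$. These functors are exact and compute Galois cohomology. By minimality, $C^i(N)=H^i(\Qp,N)$ when $N$ is simple. So $C^i=0$ for $i>2$, and $C^i(T)$ is free of finite rank over $\OO$, with reduction $C^i(\overline T)$, where $\overline T=T/\varpi$.

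Averaging a diagonal $P_\bullet\to P_\bullet\hat\otimes P_\bullet$ with its flip gives graded commutative cup products on cochains. The pairings $C^i(T)\times C^{2-i}(T^*(1))\to\OO$ are perfect, by Tate duality for simple modules and d\'evissage.

For $V$ de Rham, let $Z_f(T)\subset C^1(T)$ be the module of cocycles with class in $H^1_f(\Qp,V)$. It is saturated, of rank $\on{rk}C^0(T)+\dim t(V)$. The complex $[C^0(T)\to Z_f(T)]$ has cohomology $H^0(\Qp,T)$ and $H^1_f(\Qp,T)$. Write $[M_1:M_2]$ for the relative length of two lattices. The definition of Tamagawa numbers gives
\begin{equation}\label{tam}
v_L\Bigl(\frac{\Tam(T_1)}{\Tam(T_2)}\Bigr)\equiv[C^0(T_1):C^0(T_2)]+[Z_f(T_1):Z_f(T_2)]\pmod2.
\end{equation}
If $T$ is self-dual for a polarization, then $C^1(T)$ is a unimodular symmetric lattice. By the Bloch--Kato duality theorem and a count of ranks, $Z_f(T)$ is a Lagrangian in it.

For Lagrangians $\Phi,\Phi'$ in a quadratic space, put $(\Phi,\Phi')=(-1)^{\dim\Phi/(\Phi\cap\Phi')}$. A Lagrangian $\Phi$ defines a basis $o(\Phi)$ of the determinant $\det\Phi\otimes\det\Phi^*$ of the space, and $o(\Phi)=(\Phi,\Phi')\,o(\Phi')$. So the symbol is multiplicative. Since $p\neq2$, it is also preserved by reduction of a unimodular lattice.

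\begin{prop}\label{orient}
Let $T$ and $T'$ be self-dual lattices in polarized de Rham representations $V$ and $V'$. Given an equivariant isometry $\overline T\simeq\overline{T'}$, we have $(\overline{Z_f(T)},\overline{Z_f(T')})=w(V)w(V')$.
\end{prop}

\begin{proof}
Let $\dim V=2g$. The Pfaffian identifies $\det T$ with $\OO(g)$. This gives a basis $e$ of $\ell(T)$ whose reduction depends only on the polarized module $\overline T$.

Let $F=[C^0(T)\to Z_f(T)]$. Then $C(T)/F=F^*[-2]$, and this trivializes $\det C(T)$. Trivialize $\det C^0(T)\otimes\det C^2(T)$ by duality. The resulting basis of $\det^{-1}C(T)=\det C^1(T)$ is then $\pm o(Z_f(T))$.

After inverting $p$, the sequence $F\to C(T)\to F^*[-2]$ is the triangle \eqref{tri}. The two identifications $\det\RG_f(V)=\det^{-1}t(V)$ which enter into $\theta$ are now dual to each other, so they cancel. Hence $\theta$ sends our basis to the canonical basis of $\det\ddR(V)=\det t(V)^*\otimes\det t(V)$, which is $\pm t^{-g}e$. Therefore
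\[ \omega^{\dR}(V)\bigl(o(Z_f(T))\bigr)=\pm w(V)\,e. \]
All the signs depend only on $g$ and $\on{rk}C^0(T)$, so they are the same for $T'$. Reduce modulo $\varpi$ and apply Theorem \ref{B}.
\end{proof}

\subsection{Tamagawa numbers modulo squares}

For lattices in a polarized de Rham representation of dimension $2g$, put
\[ \mu(T_1,T_2)=(-1)^{v_L(\Tam(T_1)/\Tam(T_2))}\sgn[T_1:T_2]. \]
Then $\mu(T_1,T_3)=\mu(T_1,T_2)\mu(T_2,T_3)$. Also $\mu(T,\varpi T)=(-1)^g\chi(-1)^g=1$.

\begin{lemm}\label{scalar}
Theorem \ref{C} holds when $b\in L^\times$. That is, $\mu(T_1,T_2)=w(V)^{v_L(b)}$.
\end{lemm}

\begin{proof}
After rescaling, we may assume that $b=1$ or $b=\varpi^{-1}$.

\emph{The case $b=1$.} The lattices $M_i=C^1(T_i)$ are hyperbolic unimodular lattices in one quadratic space. Consider the spinor norm of an isometry carrying $M_1$ to $M_2$. The parity of its valuation does not depend on the isometry, since $p\neq2$. By the Iwasawa decomposition we may take one that stabilizes $Z_f(V)$, and the parity is then that of $[Z_f(T_1):Z_f(T_2)]$. By the Cartan decomposition we may take one that is diagonal in a hyperbolic basis of $M_1$, and the parity is then that of $[M_1:M_1\cap M_2]$.

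Let $N=T_1/(T_1\cap T_2)$, so that $T_2/(T_1\cap T_2)\simeq N^*(1)$. The right side of \eqref{tam} is now congruent to $\sum_i\on{length}C^i(N)$, hence to $\on{length}N$ by Tate's Euler characteristic formula. As $\sgn(N)\sgn(N^*(1))=(-1)^{\on{length}N}$, we get $\mu=1$.

\emph{The case $b=\varpi^{-1}$.} The lattice $T=T_2+(T_1\cap\varpi^{-1}T_2)$ is self-dual for $\langle\,,\rangle_1$. By the first case we may replace $T_1$ by $T$. Then $U=T_2/\varpi T$ is a Lagrangian of $\overline T$, with quotient $Q\simeq U^*(1)$. By \eqref{tam},
\begin{equation}\label{mu}
\mu(T,T_2)=(-1)^{\dim C^0(Q)}\,(\overline{Z_f(T)},C^1(U))\,\sgn(Q).
\end{equation}

Over $\OO[\sqrt\varpi]$, the lattice $T'=T_2+\sqrt\varpi\,T$ is self-dual for $\varpi^{-1/2}\langle\,,\rangle_1$. Its reduction is the hyperbolic module $U\oplus Q$, where $U$ is the image of $T_2$. Lift $C^1(U)\subset C^1(\overline T)$ to a Lagrangian $\Phi\subset C^1(T)$. Then $\Phi\subset C^1(T_2)$, so $\Phi$ also reduces to $C^1(U)$ in $C^1(\overline{T'})$. The symbol in \eqref{mu} is therefore $(Z_f(V),\Phi)=(\overline{Z_f(T')},C^1(U))$.

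By \cite{BIP2}, after extending scalars, $U$ lifts to a lattice $S$ in a crystalline representation. Let $r_1,\dots,r_g$ be its weights, of which $a$ are $\leq0$. Put $T''=S\oplus S^*(1)$. Then
\[ (Z_f(T''),C^1(S))=(-1)^{\on{rk}Z_f(S^*(1))}=(-1)^{\dim C^0(Q)+a}. \]
The local constant of $T''[1/p]$ is $1$. Since $\Gamma^*(r)\Gamma^*(1-r)=(-1)^{r-1}$ for $r\geq1$, we find
\[ w(T''[1/p])=(-1)^{\sum(r_i-1)+a}=(-1)^a\sgn(Q). \]
Proposition \ref{orient} for $T'$ and $T''$ now shows that the symbol in \eqref{mu} is $w(V)\sgn(Q)(-1)^{\dim C^0(Q)}$. So $\mu(T,T_2)=w(V)$.
\end{proof}

\begin{lemm}\label{lift}
If $k$ is large enough, an absolutely simple polarized $k[G]$-module $N$ lifts to a self-dual lattice $\tilde N$ in a polarized de Rham representation over $L$.
\end{lemm}

\begin{proof}
We have $N=\Ind_K^{\Qp}\bar\nu$, where $K$ is unramified of degree $2g$ and the conjugates of the character $\bar\nu$ are distinct. The alternating form pairs $\bar\nu$ with its conjugate under the involution of $K$. Let $K'$ be the fixed field. Then $\Ind_K^{K'}\bar\nu$ has determinant $\bar\chi$, which means that $\bar\nu|_{K'^\times}$ is $\bar\chi$ times the quadratic character of $K/K'$.

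Let $\sigma$ be the Frobenius of $K$. Define a character $\nu_0$ of $K^\times$ by $\nu_0(p)=1$ and $\nu_0(u)=\prod_{i<g}\sigma^i(u)$ for units $u$. It is de Rham, and it restricts to $\chi$ on $K'^\times$. Let $\nu$ be $\nu_0$ times the Teichm\"uller lift of $\bar\nu/\bar\nu_0$. Then $\Ind_K^{K'}\nu$ has determinant $\chi$, and we take $\tilde N=\Ind_K^{\Qp}\nu$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
The operator $b$ is self-adjoint, so each $V_\lambda$ is polarized. Conjugate eigenvalues give the same sign $w(V_\lambda)$, so $\Pi\in L^\times$. Put
\[ \tau=\mu(T_1,T_2)\,(-1)^{v_L(\Pi)}. \]
By Lemma \ref{scalar}, $\tau$ depends only on the two polarizations. It is multiplicative in orthogonal sums. We must show that $\tau=1$. An unramified extension of $L$ changes nothing, so we enlarge $k$ whenever needed.

The map $g\mapsto\mu(T,gT)$ is a homomorphism $\on{Aut}_G(V)\to\{\pm1\}$, so it is trivial on unipotent elements. Moving $T_2$ by the square root of the unipotent part of $b$, we may assume that $b$ is semisimple. Then $L[b]=\prod L_j$, with each $L_j/L$ totally ramified, and $V$ is an orthogonal sum of $L_j$-representations $V_j$. Write the first polarization on $V_j$ as an $L_j$-bilinear polarization followed by a generator of $\on{Hom}_\OO(\OO_{L_j},\OO)$.

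Suppose first that each $V_j$ has self-dual $\OO_{L_j}$-lattices for both polarizations. Lengths over $\OO$ and over $\OO_{L_j}$ agree, and $v_L\circ N_{L_j/L}=v_{L_j}$. So Lemma \ref{scalar} over the fields $L_j$ gives $\tau=1$.

We reduce to this case. Given a polarization, take a lattice $T$ contained in its dual $T^\#$. Let $\partial$ be the class of $T^\#/T$ in the Grothendieck group of finite modules, modulo the classes $[N]+[N^*(1)]$. It is additive and independent of $T$. If $T$ is maximal, then $T^\#/T$ has no nonzero isotropic submodule. For $k$ large, it is then a sum of pairwise distinct absolutely simple polarized modules. The classes of such modules are independent over $\mathbf F_2$. So $\partial=0$ if and only if there is a self-dual lattice, after enlarging $k$.

Scaling the polarization of $\tilde N\otimes L_j$ by $a\in L_j^\times$ gives $\partial=v_{L_j}(a)[N]$. We can therefore choose a sum $V'_j$ of such representations so that $\partial$ vanishes on $V_j\perp V'_j$, both for the polarization and for its multiple by a uniformizer. Let $b$ act on $V'_j$ through $L_j$, and put $V'=\perp V'_j$. By the previous case, $\tau(V\perp V')=1$.

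Over $L$, the representation $V'$ is an orthogonal sum of terms $\tilde N\otimes B_N$. Each $B_N$ is a vector space with two symmetric forms related by $b$. For both polarizations, $\partial$ vanishes on $V$ and on $V\perp V'$, hence on $V'$. So both forms on $B_N$ have discriminant of even valuation, and for $k$ large they have self-dual lattices. Tensor these with $\tilde N$. By elementary divisors and $\mu(\tilde N,\varpi\tilde N)=1$, the resulting lattices of $V'$ have $\mu=1$. The other factor of $\tau(V')$ is $\prod_Nw(\tilde N[1/p])^{v_L(\det b|B_N)}$, and its exponents are even. So $\tau(V')=1$, and hence $\tau(V)=1$.
\end{proof}

\subsection{An application}

Let $V$ be a polarized representation of $G_{\mathbf Q}$ which is unramified almost everywhere and de Rham at $p$, with weights $r_i$. Its archimedean root number is $(-1)^{\sum_{r_i\geq1}r_i}$. Let $\on{err}(V)$ be the product of its root numbers at all places and of $(-1)^{\dim H^1_f(\mathbf Q,V)-\dim H^0(\mathbf Q,V)}$. The $p$-parity conjecture says that $\on{err}(V)=1$.

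\begin{coro}\label{parity}
The sign $\on{err}(V)$ depends only on $\overline V^{\mathrm{ss}}$. If the Tate--Shafarevich groups of all abelian varieties over number fields are finite, then $(-1)^{\on{rk}A(F)}$ is the root number of $A$, for every abelian variety $A$ over a number field $F$.
\end{coro}

\begin{proof}
Take a maximal lattice $T\subset T^\#$. Then $T+\sqrt\varpi\,T^\#$ is self-dual. Choose a self-dual filtration of its reduction with semisimple graded pieces. Rescaling the steps by successive powers of a high root of $\varpi$ gives a self-dual lattice whose reduction is the associated graded module. Over $\bar k$, a semisimple polarized module is determined up to isometry by the underlying module. So if $\overline V^{\mathrm{ss}}\simeq\overline{V'}^{\mathrm{ss}}$, we may assume that there are self-dual lattices with isometric reductions.

Let $\Phi_l,\Phi'_l\subset H^1(\mathbf Q_l,\overline T)$ be the images of the two groups $H^1_f$. By the formula of Mazur and Rubin (\cite{MR}; see \cite{Ne} for this generality), the two Selmer signs differ by $\prod_l(\Phi_l,\Phi'_l)$. For $l\neq p$, the symbol is the quotient of the local root numbers, by Nekov\'a\v r \cite{Ne}. For $l=p$, Proposition \ref{orient} shows that it is the quotient of the root numbers at $p$ and $\infty$ together. This proves the first assertion.

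Assume finiteness, and let $\on{err}(A)$ be $(-1)^{\on{rk}A(F)}$ times the root number. It is unchanged by Weil restriction. The root number can be computed from any $V_pA$, also at places above $p$ \cite{CI}. So for each odd $p$, the sign $\on{err}(A)$ depends only on $A[p]^{\mathrm{ss}}$.

Let $H=\on{Gal}(F(A[3])/F)$, and suppose first that $H$ is a $2$-group. Then $A[3]\simeq T^\#/T\oplus T/3T^\#$ is polarized. A symplectic space over $\mathbf F_3$ has an odd number of orthogonal decompositions into planes, so $H$ preserves one. Thus $A[3]$ is a sum of modules induced from planes with cyclotomic determinant. Each plane is the $3$-torsion of an elliptic curve $E_i$ over a number field: the corresponding twist of $X(3)$ has genus $0$ and Hodge bundle of degree $1$, so it is a projective line. Hence $\on{err}(A)=\prod\on{err}(E_i)$. This is $1$ by \cite{DD11}, where the statement is proved for elliptic curves.

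In general we use induction theorems, in the manner of \cite{DD09}. The rule $H/H'\mapsto\on{err}(A/F(A[3])^{H'})$ defines a homomorphism on the Burnside ring of $H$, which factors through permutation characters. By Solomon's theorem, we may assume that $H=C\rtimes P$, with $C$ cyclic of odd order and $P$ a $2$-group.

Let $X=H/P=\prod_lC_l$, where the $C_l$ are the Sylow subgroups of $C$. Let $X_0$ be the same $P$-set with $C$ acting trivially. Making $C_l$ act trivially does not change the semisimplification modulo $l$. Hence $\on{err}(X\times X')=\on{err}(X_0\times X')$ for every $H$-set $X'$. The Burnside ring of $P$ modulo $2$ is local, and $X_0$ has odd cardinality, so we can take $X'$ inverse to $X_0$ in it. Then $\on{err}(A)=\on{err}(X\times X')$. This is $1$, because all stabilizers in $X\times X'$ are $2$-groups.
\end{proof}

We have not treated $p=2$. There the two orientations of a quadratic space give the same determinant modulo $\varpi$, so Theorem \ref{C} would need more than the analogue of Theorem \ref{B}.

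\end{document}
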